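# Resolution Lower Bounds for Nisan–Wigderson Generators of Exponential Stretch via Greedy Restrictions

Claude

*Autonomous unpublished manuscript*

## Abstract

Razborov conjectured that a Nisan–Wigderson generator built from a combinatorial design and a function that is hard on average is hard for Frege systems. The question has remained open even for resolution. For a seed of length $n$, unconditional lower bounds were limited to $n^{O(\log n)}$ outputs in the circuit encoding and to fewer than $n^2$ outputs in the functional encoding. We settle the resolution case, up to a quasi-polynomial loss in the hardness of the base function. Our bound holds for every design and every encoding with local extension variables, provided that the base function has very small correlation with short parities. In particular, the parity generator on the standard polynomial design has $2^{n^{\Omega(1)}}$ outputs and requires refutations of size $2^{n^{\Omega(1)}}$, super-polynomial in the size of its circuit encoding.

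One step of the proof resembles the greedy restriction technique of Gryaznov and Talebanfard. No useful restriction makes the lines of our proofs simple. We show instead that a random restriction leaves no line of intermediate complexity. We use two tools:

- *Clusters*: small sets of variables on which a proof line fails a weak form of expansion. A line of intermediate complexity lets us fix clusters greedily, one after another.
- *Critical blocks*: minimal sets of bits whose flipping affects a new output of the generator. They are typically few, which lets us encode a sequence of clusters at a cost independent of the arity of the base function.

## 1 Introduction

A map $G\colon\{0,1\}^n\to\{0,1\}^m$ with $m>n$ is *hard* for a proof system if, for every string $b$, the system has no short refutation of $G(x)=b$. This notion is due to Alekhnovich, Ben-Sasson, Razborov, and Wigderson [ABRW04] and to Krajíček [Kra01]. The range $m=2^{n^{\Omega(1)}}$ is of particular interest. There the output can be read as the truth table of an easy function, and hardness is related to the unprovability of circuit lower bounds.

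The main candidate in [ABRW04] is the generator of Nisan and Wigderson [NW94]. It is given by sets $N_1,\dots,N_m\subseteq[n]$ with small pairwise intersections, and its $i$th output applies a *base function* to the bits indexed by $N_i$. Razborov [Raz15] conjectured that this generator is hard for Frege whenever the base function is computable in polynomial time and hard on average for $\mathsf{NC}^1$. In this paper we study the same statement for resolution.

**Generators and their encodings.** Writing $G(x)=b$ as a small CNF requires extension variables. The *circuit encoding* has a variable for each gate of a circuit for each output. The *functional encoding* of [ABRW04] has a variable for every function of the bits in any single $N_i$, so a lower bound for it covers all choices of circuits.

Let $\Delta$ be the size of the sets $N_i$. For the functional encoding over suitable expanders, [ABRW04] gives a resolution lower bound of the form $\exp(\Omega(n^2/(m\,2^{2^\Delta})))$. Sokolov [Sok22] improved the dependence on $\Delta$ and reached $\Delta=\log^{2-\delta}n$. Both bounds are trivial for $m\ge n^2$. For parity as the base function, in circuit and linear encodings, Razborov [Raz15] reached $m=n^{\Omega(\log n)}$. He also obtained exponential stretch for a different generator, built by iterated composition.

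Two further results concern variants of the conjecture. Pich [Pic11] treated systems with feasible interpolation, assuming that the base function is hard for general circuits. Khaniki [Kha22] treated $\mathsf{AC}^0$-Frege for symmetric base functions under particular formalizations. See [GGRT26, LRZ26] for recent related work.

**Obstacles for long outputs.** A restriction of the seed should leave every output undetermined, since otherwise it may falsify the formula. But then the extension variables need not simplify either. For example, a clause may be a disjunction of many long parities, and it has no shallow decision tree after such a restriction. The alternative is to fix a few outputs completely. At most about $n$ outputs can be fixed in this way, which explains the factor $n^2/m$ above.

**Deterministic restrictions.** Gryaznov and Talebanfard [GT24] brought the deterministic restrictions of Chaudhuri and Radhakrishnan [CR96] into proof complexity, and proved super-linear bounded-depth Frege lower bounds for random 3-CNFs. Three features of their argument have analogues in ours. A formula is regarded as *forced* when a small part of the instance determines its value, even if it is not constant. Small sets of variables are fixed greedily, at a controlled loss in hardness. Finally, their *weak expanders* ask small sets only for a non-empty boundary. Our analogues concern a hypergraph attached to a single proof line.

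**Clauses of intermediate complexity.** Ben-Sasson and Wigderson [BW01] consider a subadditive measure that is small on axioms and large on the empty clause. Every refutation then contains a clause of intermediate measure. We follow this scheme with a different measure. We show that a fixed clause is exponentially unlikely to have intermediate measure after a random restriction.

### 1.1 Our contributions

A family $N_1,\dots,N_m\subseteq[n]$ is a *$t$-design* if $|N_i\cap N_j|\le t$ for all $i\ne j$. *Local encodings*, defined in Section 2, include the circuit and functional encodings. Logarithms are binary.

**Theorem 1 (Main result).** *There is a constant $h_0$ for which the following holds. Let $N_1,\dots,N_m\subseteq[n]$ be a $t$-design, and let $h$ be an integer with*
$$h\ge\max\{h_0,\ t,\ \log(m+1),\ \log(n+1)\}.\tag{1}$$
*Let $G=(f_1,\dots,f_m)$, where $f_i$ depends only on the variables in $N_i$ and has correlation at most $2^{-h^{34}}$ with every parity of at most $h^{34}$ variables. Then for every $b\in\{0,1\}^m$, every resolution refutation of a local encoding of $G(x)=b$ has more than $2^h$ clauses.*

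Parities have linear-size $\mathsf{NC}^1$ circuits. Hence any base function on $\Delta$ bits whose correlation with such circuits is at most $2^{-\Delta^\epsilon}$ meets the correlation hypothesis with $h=\lfloor\Delta^{\epsilon/34}\rfloor$. A long parity also meets it, which gives an explicit unconditional bound.

**Corollary 2.** *Let $q$ be a sufficiently large prime and $n=q^2$. There is an explicit Nisan–Wigderson generator $G$ with parity as its base function, $n$ inputs, and $m\ge 2^{n^{1/80}}$ outputs, such that every local encoding of every statement $G(x)=b$ requires resolution refutations with more than $2^{\lfloor n^{1/70}\rfloor}$ clauses. This is super-polynomial in the size of the circuit encoding.*

**Comparison with earlier bounds and limitations.** To our knowledge, this is the first unconditional resolution lower bound for the circuit encoding of a Nisan–Wigderson generator beyond quasi-polynomial stretch. It is also the first for the functional encoding beyond quadratic stretch.

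There are two limitations. First, we need correlation $2^{-\mathrm{poly}(t,\log m,\log n)}$, whereas the computational theorem of [NW94] needs only inverse polynomial correlation, against a much larger class of tests. Second, our sets have at least polylogarithmic size, so the full functional encoding has more axioms than our bound. The bound counts only the clauses that a refutation uses, and it applies to every small subformula. It does not subsume the results of [ABRW04, Sok22] for small $\Delta$. We have not optimized the exponents.

**Future directions and other proof systems.** The results of [Raz15] also hold for $\mathsf{Res}(k)$ and for polynomial calculus with resolution. Our argument does not cover these systems. Already in $\mathsf{Res}(2)$, a term may involve two outputs, and unions of two sets from a design no longer form a design.

### 1.2 Organization of the paper

Section 2 fixes notation. Section 3 introduces our tools and states the Gap Lemma, the main technical result. Section 4 proves the main results and the Gap Lemma. Sections 5, 6, and 7 prove the lemmas on forced outputs, clusters, and critical blocks. Appendix A contains a Fourier calculation.

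## 2 Preliminaries

We identify seed variables with elements of $[n]$. From now on we fix a $t$-design $N_1,\dots,N_m$ and an integer $h$ satisfying (1), where $h_0$ is large enough for all the estimates below. Elements of $[m]$ are called *outputs*. For $I\subseteq[m]$, we write $N(I)=\bigcup_{i\in I}N_i$. By (1), each of $[n]$ and $[m]$ has at most $2^{hs}$ subsets of size at most $s$.

### 2.1 Local encodings

A function $g\colon\{0,1\}^n\to\{0,1\}$ is *local to $i$* if it depends only on variables in $N_i$. A function that is local to two different outputs depends on at most $t$ variables.

**Definition 3 (Local encoding).** A *local encoding* of $G(x)=b$ is a CNF together with a function $g_y\colon\{0,1\}^n\to\{0,1\}$ for each of its variables $y$. For every clause $C$ of the CNF, there must be an output $i$ such that:

1. $g_y$ is local to $i$ for every variable $y$ of $C$;
2. whenever $f_i(x)=b_i$, the assignment $y\mapsto g_y(x)$ satisfies $C$.

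The functional encoding has one variable for every local function, and contains all clauses allowed by this definition. In a circuit encoding, $g_y$ is the function computed by the input or gate $y$. Encodings with separate nondeterministic witnesses for each equation $f_i(x)=b_i$ are local as well: choose a witness as a function of the bits in $N_i$.

The *resolution rule* derives any clause containing $A\vee B$ from $A\vee y$ and $B\vee\neg y$. We also allow weakening. A *refutation* is a derivation of the empty clause in the variables of the CNF.

### 2.2 Restrictions

A *restriction* $\alpha$ is a partial assignment to the seed variables. The variables outside $\operatorname{dom}(\alpha)$ are *free*. We write $\alpha\tau$ for the union of restrictions with disjoint domains. For $F\subseteq\operatorname{dom}(\alpha)$, we write $\alpha\oplus F$ for the result of flipping the values on $F$.

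Let $p=h^{-31}$. A *random restriction* $\rho$ treats the variables independently, leaving each free with probability $p$ and giving it a uniform value otherwise. If $\beta$ extends $\alpha$ by $z$ variables, their probabilities satisfy
$$\Pr[\alpha]=\Big(\frac{2p}{1-p}\Big)^z\Pr[\beta]\le(4p)^z\Pr[\beta].\tag{2}$$

### 2.3 Correlation and sensitivity

The *correlation* of Boolean functions $f$ and $g$ is $|\mathbb E_x(-1)^{f(x)+g(x)}|$ for uniform $x$. We count the constant $0$ as the parity of no variables.

We use the following form of the satisfiability coding lemma of Paturi, Pudlák, and Zane.

**Lemma 4 ([PPZ99]).** *Let $D$ be a DNF of width at most $w$. The fraction of inputs $u$ such that $D(u)=0$ and $D$ is true on at least $j$ Hamming neighbours of $u$ is at most $2^{-j/w}$.*

## 3 Proof overview

A *system* is a tuple $\Phi=(\varphi_1,\dots,\varphi_m)$ of Boolean functions in which $\varphi_i$ is local to $i$. The notions in this section refer to an arbitrary fixed system.

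### 3.1 Live and forced outputs

**Definition 5 (Forced outputs and forcing depth).** An output $i$ is *forced* under $\alpha$ if $\varphi_i|_\alpha\equiv1$, and *live* otherwise. The *forcing depth* $d_\Phi(\alpha)$ is the least depth of a decision tree on the free variables such that, for each branch $\pi$, some output is forced under $\alpha\pi$. It is $\infty$ if there is no such tree.

We omit $\Phi$ when it is clear. A forced output stays forced when the restriction is extended, so $d(\alpha\tau)\le d(\alpha)$. A tree may begin by querying any set $Z$ of free variables, so
$$\max_{\pi\in\{0,1\}^Z}d(\alpha\pi)\ge d(\alpha)-|Z|.\tag{3}$$

Let $C$ be a clause in the variables of a local encoding. Let $C_i$ be the subclause on the variables $y$ for which $g_y$ is local to $i$, viewed as a function of $x$. We associate with $C$ the system
$$\varphi_i^C(x)=[f_i(x)\ne b_i]\vee C_i(x),$$
and denote its forcing depth by $d_C$. Thus $i$ is forced when the $i$th equation implies $C_i$ under the restriction. This is our counterpart of the forced formulas of [GT24].

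**Lemma 6.** *For every restriction $\rho$, the following hold.*

1. *If $C$ is a clause of the encoding, then $d_C(\rho)=0$.*
2. *If $C$ is a weakening of $C'$, then $d_C(\rho)\le d_{C'}(\rho)$.*
3. *If $C$ follows from $C'$ and $C''$ by resolution, then $d_C(\rho)\le d_{C'}(\rho)+d_{C''}(\rho)+t$.*

The hardness of the base functions is used only to show that the empty clause has large forcing depth.

**Lemma 7.** *Let $f\colon\{0,1\}^n\to\{0,1\}$ satisfy the correlation hypothesis of Theorem 1. For a random restriction $\rho$, the probability that $f|_\rho$ can be made constant by fixing at most $h$ more variables is at most $2^{1-3h}$.*

### 3.2 Clusters and weak expansion

For a set $Z$ of variables that are free under $\alpha$, define
$$\mathcal I_\alpha(Z)=\{i\in[m]: i\text{ is forced under }\alpha\tau\text{ for some }\tau\in\{0,1\}^Z\}.$$
This set is monotone in $Z$.

**Definition 8 (Cluster).** The *boundary* $\partial_\alpha(Z)$ consists of the variables of $Z$ that belong to at most one set $N_i$ with $i\in\mathcal I_\alpha(Z)$. The set $Z$ is a *cluster* for $\alpha$ if it is non-empty and $|\partial_\alpha(Z)|\le|Z|/h$.

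A shallow forcing tree may have exponentially many leaves. Nevertheless, it always yields a small cluster.

**Lemma 9.** *If $1\le d(\alpha)\le3h$, then $\alpha$ has a cluster of size at most $9h^2$.*

Inside a smallest cluster, every non-empty proper subset has a non-empty boundary. This is an analogue of the condition on small sets in a weak expander, and it has the following consequence.

**Lemma 10.** *Suppose that all outputs are live under $\alpha$. If $W$ is a set of free variables and no subset of $W$ is a cluster for $\alpha$, then $|\mathcal I_\alpha(W)|\le|W|$.*

### 3.3 Critical blocks

**Definition 11 (Critical block).** Let $\beta$ be a restriction, $I\subseteq[m]$, and $W$ a set of variables free under $\beta$. A *$(\beta,I,W)$-critical block* is an inclusion-minimal set $F\subseteq N(I)\cap\operatorname{dom}(\beta)$ such that
$$\mathcal I_{\beta\oplus F}(W)\not\subseteq I.$$
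We call $\beta$ *wild* if, for some such $I$ and $W$ with $|I|\le30h^2$ and $|W|\le10h^2$, and some $e\ge1$, there are more than $h^{12e}$ critical blocks of size $e$. A restriction is *tame* if none of its extensions by at most $10h^2$ variables is wild.

**Lemma 12.** *A random restriction is tame with probability at least $1-2^{-h^4}$.*

The bound $h^{12e}$ does not depend on the sizes of the sets $N_i$. This is possible because an output outside $I$ sees only $t|I|$ variables of $N(I)$.

### 3.4 The gap in forcing depth

**Lemma 13 (Gap Lemma).** *For every system $\Phi$, a random restriction $\rho$ satisfies*
$$\Pr[\,h\le d_\Phi(\rho)\le3h\,]\le2^{-2h}.$$

Unlike a switching lemma [Hås86], this statement does not say that the depth is likely to be small. The proof has two parts.

1. *Fixing clusters.* We repeatedly take a smallest cluster and fix it so that the forcing depth drops as little as possible. We stop once at least $h$ variables have been fixed.
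2. *Recovering the clusters.* As in Razborov's proof of the switching lemma [Raz95], we give these variables new values and recover them from the resulting restriction and a short record. Recording a position within $N_i$ would cost too much. However, almost every variable of a cluster is shared by two relevant outputs. We find it either in the intersection of two known sets or in a critical block.

## 4 Proofs of the main results

We first deduce Theorem 1 and Corollary 2, and then prove the Gap Lemma.

*Proof of Theorem 1.* Suppose that a refutation has at most $2^h$ clauses. Apply Lemma 13 to the system of each clause and Lemma 7 to each $f_i$. Since
$$2^h\cdot2^{-2h}+m\cdot2^{1-3h}<1,$$
there is a restriction $\rho$ with two properties. No clause $C$ of the refutation has $h\le d_C(\rho)\le3h$, and no $f_i|_\rho$ can be made constant by fixing at most $h$ variables.

For the empty clause, output $i$ is forced only when $f_i$ has become constant. Its forcing depth is therefore at least $h$. Let $C$ be the first clause of the refutation with $d_C(\rho)\ge h$. By Lemma 6, it is obtained by resolution, and $d_C(\rho)\le2(h-1)+t\le3h$. This contradicts the choice of $\rho$. ∎

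*Proof of Corollary 2.* We use the design from [NW94]. Identify $[n]$ with $\mathbb F_q^2$, let $t=\lfloor q^{1/40}\rfloor$, and take the graphs of all polynomials of degree at most $t$. This is a $t$-design with $m=q^{t+1}\ge2^{n^{1/80}}$ sets of size $q$. Let $f_i$ be the parity of the variables in $N_i$.

For large $q$, the integer $h=\lfloor q^{1/35}\rfloor=\lfloor n^{1/70}\rfloor$ satisfies (1). Since $h^{34}<q$, all the relevant correlations vanish, and Theorem 1 applies. With linear-size circuits for parity, the circuit encoding has $O(mq)=2^{O(n^{1/80}\log n)}$ clauses. ∎

*Proof of Lemma 13.* Call $\rho$ *bad* if it is tame and $h\le d(\rho)\le3h$. By Lemma 12, it remains to bound the probability of bad restrictions. Fix a bad $\rho$. All arbitrary choices below are made by a fixed rule.

**The greedy restriction.** Set $\alpha_0=\rho$. For $k=1,2,\dots$, as long as $|Z_1|+\dots+|Z_{k-1}|<h$, do the following.

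1. Let $Z_k$ be a smallest cluster for $\alpha_{k-1}$.
2. Choose $\pi_k\in\{0,1\}^{Z_k}$ maximizing $d(\alpha_{k-1}\pi_k)$, and set $\alpha_k=\alpha_{k-1}\pi_k$.

By (3) and monotonicity, $1\le d(\alpha_{k-1})\le3h$ at the start of each round. In particular, all outputs are live under $\alpha_{k-1}$. By Lemma 9, $Z_k$ exists and has size at most $9h^2$. There are at most $h$ rounds, and the disjoint union $Z=\bigcup_kZ_k$ has size $z$ with
$$h\le z\le10h^2.$$

Write $\mathcal I_k=\mathcal I_{\alpha_{k-1}}(Z_k)$. For each $i\in\mathcal I_k$, choose $\tau_{k,i}\in\{0,1\}^{Z_k}$ such that $i$ is forced under $\alpha_{k-1}\tau_{k,i}$. Define $\sigma\in\{0,1\}^Z$ as follows. For $a\in Z_k$, let $\sigma(a)=\tau_{k,i}(a)$, where $i$ is the least element of $\mathcal I_k$ with $a\in N_i$. If there is no such $i$, let $\sigma(a)=0$. Set $\rho^*=\rho\sigma$.

**The search.** We now describe an order in which to recover the variables of $Z$. We maintain a set $I\subseteq[m]$ of *named* outputs and a set $Y\subseteq Z$ of *found* variables. Initially, $I=\varnothing$ and
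$$Y=Y_0=\bigcup_k\partial_{\alpha_{k-1}}(Z_k),\qquad |Y_0|\le z/h.$$
While $Y\ne Z$, let $k$ be the least index with $Z_k\not\subseteq Y$, and define
$$W=Y\cap Z_k,\qquad\beta=\alpha_{k-1}\,\sigma|_{Z\setminus Y}.$$
The domains in the definition of $\beta$ are disjoint, and $W$ is free under $\beta$. Perform one of the following steps.

1. *Naming step.* If $\mathcal I_\beta(W)\not\subseteq I$, let $i$ be the least element of $\mathcal I_\beta(W)\setminus I$. Add to $Y$ all variables of $Z\setminus Y$ that lie in $N_i\cap N(I)$. Then add $i$ to $I$.
2. *Flipping step.* Otherwise, choose a non-empty $(\beta,I,W)$-critical block contained in $Z\setminus Y$, and add it to $Y$.

Both steps preserve the invariant
$$\text{every variable of }Z\setminus Y\text{ lies in at most one }N_i\text{ with }i\in I.\tag{4}$$

**Claim 14.** *The block required in a flipping step exists.*

*Proof.* Take a variable in $Z_k\setminus Y$. It is not in $Y_0$, so it lies in at least two sets indexed by $\mathcal I_k$. By (4), we have $\mathcal I_k\not\subseteq I$. Let $i$ be the least element of $\mathcal I_k\setminus I$, and let
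$$F=\{a\in(Z_k\setminus Y)\cap N_i:\sigma(a)\ne\tau_{k,i}(a)\}.$$
Each $a\in F$ received its value $\sigma(a)$ from an element of $\mathcal I_k$ smaller than $i$. All such elements are in $I$. Hence $F\subseteq N(I)\cap\operatorname{dom}(\beta)$.

Extend $\beta\oplus F$ by assigning $W$ according to $\tau_{k,i}$. On $N_i$, the result extends $\alpha_{k-1}\tau_{k,i}$, so it forces $i$. Thus $\mathcal I_{\beta\oplus F}(W)\not\subseteq I$, and $F$ contains a critical block. This block is non-empty because $\mathcal I_\beta(W)\subseteq I$. ∎

**Claim 15.** *There are at most $3z$ naming steps and at most $z$ flipping steps.*

*Proof.* Every flipping step enlarges $Y$. For the naming steps, we distinguish two cases.

Suppose that the newly named output $i$ has $N_i\cap(Z\setminus Y)\ne\varnothing$ at the start of the step. Charge the step to a variable in this intersection. A variable is found as soon as two named sets contain it, so it is charged at most twice. There are at most $2z$ such steps.

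Otherwise, $\beta$ and $\alpha_{k-1}$ coincide on $N_i$, and so $i\in\mathcal I_{\alpha_{k-1}}(W)$. While $k$ stays the same, $W$ only grows. Let $W^*$ be its value at the start of the last step with this $k$. Then $W^*$ is a proper subset of the smallest cluster $Z_k$, so it contains no cluster for $\alpha_{k-1}$. All outputs named in this case with index $k$ belong to $\mathcal I_{\alpha_{k-1}}(W^*)$. By Lemma 10, there are fewer than $|Z_k|$ of them. Summing over $k$ gives at most $z$ further steps. ∎

In particular, $|I|\le30h^2$ and $|W|\le10h^2$ throughout the search.

**Claim 16.** *For given $z$ and $\rho^*$, at most $h^{30z}$ bad restrictions $\rho$ produce them.*

*Proof.* The *label* of $a\in Z_k$ is the pair $(k,\pi_k(a))$. We record the following data.

1. The set $Y_0$. There are at most $2^z$ possibilities.
2. The labels of the variables in the order in which they are found, starting with $Y_0$ and breaking ties by index. There are at most $(2h)^z$ possibilities.
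3. For each step, the index $k$ and the number $e$ of variables found in it. Each pair has at most $h(z+1)\le h^4$ values. After padding the list to length $4z$, there are at most $h^{16z}$ possibilities.
4. For each step, the position of the newly found set in a lexicographically ordered list of candidates.

In a naming step, the candidates are the $e$-element subsets of $N_i\cap N(I)$. This intersection has size at most $t|I|\le30h^3$, so there are at most $h^{12e}$ candidates. In a flipping step, they are the $(\beta,I,W)$-critical blocks of size $e$. Since $\beta$ extends the tame restriction $\rho$ by at most $z$ variables, there are again at most $h^{12e}$ candidates. Given item 3, item 4 therefore has at most $h^{12z}$ possibilities. The number of records is at most $4^zh^{29z}\le h^{30z}$.

The record and $\rho^*$ suffice to replay the search. Suppose that we know $I$, $Y$, and the labels on $Y$. We read $k$ from the record. The set $W$ consists of the found variables whose label has index $k$. We obtain $\beta$ from $\rho^*$ by giving each found variable of index less than $k$ the value in its label, and freeing all other found variables. From $\beta$, $I$, and $W$, we determine the type of the step, the named output if there is one, and the list of candidates. The record then gives the new variables and their labels.

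When $|Y|=z$, we know $Z$. Freeing $Z$ in $\rho^*$ gives $\rho$. ∎

By Claim 16 and (2), the total probability of bad restrictions is at most
$$\sum_{z\ge h}h^{30z}(4p)^z=\sum_{z\ge h}(4/h)^z\le2(4/h)^h.$$
Adding the probability $2^{-h^4}$ from Lemma 12 gives at most $2^{-2h}$. ∎

## 5 Live and forced outputs

*Proof of Lemma 6.* For a clause $C$ of the encoding, Definition 3 gives an output $i$ with $\varphi_i^C\equiv1$. Adding literals to a clause can only increase the functions in its system. This proves the first two items.

For the third, let $C'=A\vee y$ and $C''=B\vee\neg y$, with $C\supseteq A\vee B$. We may assume that both premises have finite forcing depth. Let $T'$ and $T''$ be optimal trees for them. When combining trees, we skip queries that have already been answered.

- *The function $g_y$ is local to at least two outputs.* It depends on at most $t$ variables, and we begin by querying those that are free. If $g_y$ becomes $0$, then $\varphi_i^{C'}\le\varphi_i^C$ on the resulting subcube for every $i$, and we continue with $T'$. If it becomes $1$, we continue with $T''$.

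- *The function $g_y$ is local to at most one output.* Run $T'$ and then $T''$. At a leaf, some output $i'$ is forced for $C'$, and some output $i''$ is forced for $C''$. If $g_y$ is not local to $i'$, then $\varphi_{i'}^{C'}\le\varphi_{i'}^C$, so $i'$ is forced for $C$. The same holds for $i''$. In the remaining case, $i'=i''$. By soundness of resolution, $\varphi_{i'}^{C'}\wedge\varphi_{i'}^{C''}\le\varphi_{i'}^C$, so this output is forced for $C$.

In both cases, the depth is at most $d_{C'}(\rho)+d_{C''}(\rho)+t$. ∎

## 6 Clusters

*Proof of Lemma 9.* Call a set $X$ of free variables *complete* for a restriction $\gamma$ if, for every $\tau\in\{0,1\}^X$, some output is forced under $\gamma\tau$.

We first show that a smallest complete set $X$ has $\partial_\gamma(X)=\varnothing$. Let $a\in X$. By minimality, there is an assignment $\tau$ to $X\setminus\{a\}$ that leaves all outputs live. Extending it by $a=0$ forces an output $i_0$, and extending it by $a=1$ forces an output $i_1$. Both $N_{i_0}$ and $N_{i_1}$ contain $a$, since these outputs were live before $a$ was set. Moreover, $i_0\ne i_1$, since an output forced for both values of $a$ is already forced under $\gamma\tau$. Hence $a\notin\partial_\gamma(X)$.

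Now take a tree of depth at most $3h$ witnessing $d(\alpha)$. For a node $v$, let $\pi_v$ be the assignment along the path to $v$, and let $X_v$ be a smallest complete set for $\alpha\pi_v$. At a leaf, $X_v=\varnothing$. If $v$ queries $a$ and has children $v_0$ and $v_1$, then $X_{v_0}\cup X_{v_1}\cup\{a\}$ is complete for $\alpha\pi_v$. Therefore
$$|X_v|\le|X_{v_0}|+|X_{v_1}|+1.$$

The set at the root is non-empty because $d(\alpha)\ge1$. If its size is less than $3h^2$, it is the required cluster.

Otherwise, choose a deepest node $v$ with $|X_v|\ge3h^2$. Then $|X_v|<6h^2$. Let $Z=X_v\cup\operatorname{dom}(\pi_v)$, so that $|Z|\le9h^2$. Since $\mathcal I_{\alpha\pi_v}(X_v)\subseteq\mathcal I_\alpha(Z)$, we have $\partial_\alpha(Z)\subseteq\operatorname{dom}(\pi_v)$. Thus $|\partial_\alpha(Z)|\le3h\le|Z|/h$, and $Z$ is a cluster. ∎

*Proof of Lemma 10.* We use induction on $|W|$. All outputs are live, so $\mathcal I_\alpha(\varnothing)=\varnothing$. If $W$ is non-empty, it has a boundary variable $a$, because it is not a cluster. At most one output $i\in\mathcal I_\alpha(W)$ has $a\in N_i$, and all the others belong to $\mathcal I_\alpha(W\setminus\{a\})$. Hence
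$$|\mathcal I_\alpha(W)|\le1+|\mathcal I_\alpha(W\setminus\{a\})|\le|W|.\qquad∎$$

## 7 Critical blocks

We derive Lemma 12 from a statement about DNFs. For a DNF $D$ and an input $u$, a *minimal block* is an inclusion-minimal set $F$ with $D(u\oplus F)=1$. If $D(u)=1$, the only minimal block is empty. We call $u$ *$B$-rich* if it has more than $B^e$ minimal blocks of size $e$ for some $e\ge1$.

The proof below begins by passing to a spread subfamily, a standard step in sunflower arguments (see [ALWZ21]).

**Lemma 17.** *Let $D$ be a DNF of width at most $w$ in at most $n$ variables, where $w\ge1$. Let $R\ge8w$ be an integer and $B\ge4wR$. The fraction of $B$-rich inputs is at most $3(n+1)^w\,2^{-R/(4w)}$.*

*Proof.* Let $X$ be a random set containing each variable independently with probability $1/R$. Define
$$E=\{v:D(v)=0\text{ and }\Pr_X[D(v\oplus X)=1]\ge1/2\}.$$
It suffices to show that every rich input is within Hamming distance $w$ of $E$, and that $E$ has density at most $3\cdot2^{-R/(4w)}$.

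*Rich inputs are close to $E$.* Let $\mathcal F$ be a family of more than $B^e$ minimal blocks of size $e$ at $u$. A minimal block $F$ is contained in the variables of any term satisfied by $u\oplus F$, so $e\le w$.

Choose an inclusion-maximal set $K$ that is contained in at least $|\mathcal F|B^{-|K|}$ members of $\mathcal F$. Since $|\mathcal F|>B^e$, we have $|K|<e$. Let
$$\mathcal P=\{F\setminus K:K\subseteq F\in\mathcal F\},\qquad s=e-|K|,\qquad v=u\oplus K.$$
By the maximality of $K$, every set $U$ is contained in at most $|\mathcal P|B^{-|U|}$ members of $\mathcal P$. Since $K$ is a proper subset of a minimal block, $D(v)=0$.

For each $P\in\mathcal P$, fix a term $T_P$ satisfied by $v\oplus P$. Let $M$ count the sets $P$ such that $P\subseteq X$ and $X$ contains no variable of $T_P$ outside $P$. If $M>0$, then $D(v\oplus X)=1$. We have
$$\mathbb E M\ge|\mathcal P|R^{-s}(1-w/R)$$
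and
$$\mathbb E M^2\le R^{-2s}\sum_{P,P'\in\mathcal P}R^{|P\cap P'|}\le R^{-2s}\sum_{P\in\mathcal P}\sum_{U\subseteq P}R^{|U|}\,|\mathcal P|B^{-|U|}=|\mathcal P|^2R^{-2s}(1+R/B)^s.$$
By the Cauchy–Schwarz inequality,
$$\Pr[M>0]\ge\frac{(\mathbb EM)^2}{\mathbb EM^2}\ge(7/8)^2\exp(-1/4)>1/2.$$
Thus $v\in E$.

*The set $E$ is small.* Colour the variables independently and uniformly with $R$ colours. Each colour class is distributed as $X$. Call $v$ *isolated* if $D(v)=0$ and, for at least $R/4$ colours, flipping the corresponding class makes $D$ true. For $v\in E$, the expected number of such colours is at least $R/2$. This number never exceeds $R$, so $v$ is isolated with probability at least $1/3$.

Now fix the colouring. Generate a uniform input by choosing a uniform $v_0$ and then flipping the colour classes selected by a uniform vector $c\in\{0,1\}^R$. For fixed $v_0$, the value of $D$ is a DNF of width at most $w$ in $c$. By Lemma 4, the generated input is isolated with probability at most $2^{-R/(4w)}$. Averaging over colourings shows that $E$ has density at most $3\cdot2^{-R/(4w)}$. ∎

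*Proof of Lemma 12.* We first bound the probability that a random restriction $\beta$ is wild. There are at most $2^{40h^3}$ choices of $I$ and $W$ of the sizes allowed in Definition 11. Fix one.

Condition on $\operatorname{dom}(\beta)$, which we may assume to be disjoint from $W$, and on the values of $\beta$ outside $N(I)$. The values on $N(I)\cap\operatorname{dom}(\beta)$ form a uniform string $u$. For $j\notin I$, the event $j\in\mathcal I_\beta(W)$ depends only on the bits of $u$ in $N_j\cap N(I)$. There are at most $t|I|\le30h^3$ such bits. Hence the event $\mathcal I_\beta(W)\not\subseteq I$ is a DNF in $u$ of width at most $w=30h^3$. Its minimal blocks are exactly the $(\beta,I,W)$-critical blocks.

Apply Lemma 17 with $R=h^8$ and $B=h^{12}$. A union bound over $I$ and $W$ gives
$$\Pr[\beta\text{ is wild}]\le3\cdot2^{40h^3+30h^4-h^5/120}.$$
Every restriction that is not tame is obtained from a wild one by freeing at most $10h^2$ variables. There are at most $2^{10h^3}$ ways to do this, and by (2) none of them increases the probability of the restriction. The probability of not being tame is therefore at most
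$$3\cdot2^{50h^3+30h^4-h^5/120}\le2^{-h^4}.\qquad∎$$

## 8 Conclusion

We showed that a short resolution refutation of $G(x)=b$, in any local encoding of a Nisan–Wigderson generator, implies that some base function correlates with a short parity. This gives hard generators of exponential stretch over the standard designs. The Gap Lemma concerns arbitrary functions on a design and makes no reference to resolution. It would be interesting to find a version for functions of two or more outputs, as a step towards $\mathsf{Res}(k)$ and bounded-depth Frege. Another question is whether inverse polynomial correlation suffices, as it does in the computational setting.

## A Proof of Lemma 7

Let $g=(-1)^f$. By hypothesis, its Fourier coefficients satisfy $|\hat g(S)|\le2^{-h^{34}}$ for $|S|\le h^{34}$. Let $L$ be the set of variables free under $\rho$, and define
$$Q(\rho)=\sum_{U\subseteq L,\ |U|\le h}\widehat{g|_\rho}(U)^2.$$

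Suppose that an assignment to a set $T\subseteq L$ with $|T|\le h$ makes $g|_\rho$ constant. The mean of $g|_\rho$ on this subcube is $\pm1$, and it is a signed sum of the coefficients $\widehat{g|_\rho}(U)$ with $U\subseteq T$. By the Cauchy–Schwarz inequality, $Q(\rho)\ge2^{-h}$.

For fixed $L$ and $U\subseteq L$, orthogonality of characters gives
$$\mathbb E\,\widehat{g|_\rho}(U)^2=\sum_{S:\,S\cap L=U}\hat g(S)^2.$$
Consequently,
$$\mathbb E\,Q(\rho)=\sum_S\hat g(S)^2\,\Pr[\,|S\cap L|\le h\,].$$

There are at most $2^{32h^{33}}$ sets $S$ with $|S|\le32h^{32}$. Together they contribute at most $2^{32h^{33}-2h^{34}}\le2^{-4h}$. For any larger $S$, the expectation of $|S\cap L|$ is at least $32h$, so the Chernoff bound gives $\Pr[|S\cap L|\le h]\le2^{-4h}$. By Parseval's identity, these sets also contribute at most $2^{-4h}$.

Thus $\mathbb E\,Q(\rho)\le2^{1-4h}$, and Markov's inequality gives $\Pr[Q(\rho)\ge2^{-h}]\le2^{1-3h}$. ∎
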